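\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Bad}{\mathbf{Bad}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\bs}{\backslash}

\begin{document}

\title[The Katok-Spatzier-Margulis conjecture]{The Katok-Spatzier-Margulis conjecture and compact quotients of $\PSL_2(\RR)\times\PSL_2(\RR)$}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for infinitely many commensurability classes of irreducible cocompact lattices in $\PSL_2(\RR)\times\PSL_2(\RR)$, the diagonal group has a closed invariant set that contains no compact orbit. Consequently the Weyl chamber flow has minimal sets and ergodic measures that are not homogeneous, although it has no rank one factor. In particular, the entropy assumption in Lindenstrauss's measure classification theorem cannot be dropped for these spaces.
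\end{abstract}

\maketitle

\section{Introduction}

For $s\in[0,1]$, let
$$\Bad(s,1-s)=\{(x,y)\in\RR^2:\inf_{q\ge1}\max\{q^s\|qx\|,q^{1-s}\|qy\|\}>0\}.$$
Schmidt conjectured that any two of these sets meet. This was proved by Badziahin, Pollington and Velani \cite{BPV}. Using Schmidt's game, An \cite{An} extended it to arbitrary countable families of weights, and Wu \cite{Wu} has recently proved the winning property for weighted badly approximable matrices of any size.

The question behind Schmidt's conjecture is Littlewood's. A counterexample to Littlewood's conjecture would belong to all the sets $\Bad(s,1-s)$ with one and the same constant. In dynamical terms, a game controls an orbit in countably many directions of the diagonal group, with a loss for each new direction. Littlewood's problem asks whether a whole cone of directions can be controlled uniformly. Following Cassels and Swinnerton-Dyer \cite{CS}, it has been expected that this can happen only for algebraic reasons. Katok and Spatzier \cite{KS} and Margulis \cite{Ma} made this expectation into general conjectures: for a diagonal group of dimension at least two, orbit closures and ergodic measures should be homogeneous unless they come from a rank one factor. For $\SL_n(\RR)/\SL_n(\ZZ)$, An and Weiss \cite{AW} reduced the case of bounded orbits to the statement that compact minimal sets are single orbits. The following is known.
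\begin{itemize}
\item Ergodic measures of positive entropy are homogeneous on irreducible quotients of $\SL_2(\RR)\times\SL_2(\RR)$ (\cite{Li}) and on $\SL_n(\RR)/\SL_n(\ZZ)$, $n\ge3$ (\cite{EKL}).
\item Rank one factors do occur, by an example of Rees (see \cite{LW}).
\item There are irregular orbits that spiral towards finitely many closed orbits of proper subgroups (\cite{Mau,Sh,To}).
\item Wang and Wei \cite{WW} have constructed bounded orbits with complicated closures in $\mathrm{Sp}_{2m}(\RR)/\mathrm{Sp}_{2m}(\ZZ)$, and for non-maximal diagonal groups in $\SL_n(\RR)/\SL_n(\ZZ)$. Their symplectic examples start from a bounded geodesic on the modular surface. In positive characteristic there is an example of Huang and Shi \cite{HS}.
\end{itemize}

The basic compact case of the conjectures is an irreducible quotient of
$$G^\circ=\PSL_2(\RR)\times\PSL_2(\RR),$$
with its connected diagonal group $A^\circ\cong\RR^2$. Here there are no cusps, no intermediate closed orbits and no rank one factors. The conjectures then say that every $A^\circ$-orbit is compact or dense, and that every ergodic measure is the Haar measure or sits on a compact orbit. We show that both statements are false.

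\begin{theorem}\label{T:main}
Let $K$ be a real quadratic field in which $2$ splits. There exist an irreducible cocompact arithmetic lattice $\Gamma^\circ\subset G^\circ$, defined by a ternary quadratic form over $K$, and a nonempty closed $A^\circ$-invariant set $Y\subset\Gamma^\circ\bs G^\circ$ such that:
\begin{itemize}
\item[(1)] $Y$ contains no compact $A^\circ$-orbit;
\item[(2)] every neighborhood of $Y$ contains a compact $A^\circ$-orbit;
\item[(3)] $Y$ has Hausdorff dimension $2$.
\end{itemize}
\end{theorem}

For example, one may take $K=\QQ(\sqrt{17})$. Different fields give non-commensurable lattices. We call an $A^\circ$-invariant set (or probability measure) \emph{homogeneous} if it is a closed orbit (or the invariant probability measure on an orbit) of a closed subgroup $L\supset A^\circ$.

\begin{corollary}\label{C:main}
The action of $A^\circ$ on $\Gamma^\circ\bs G^\circ$ has a minimal set and an ergodic probability measure that are not homogeneous. It also has infinitely many compact orbits whose union is not dense.
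\end{corollary}

\begin{proof}
Take any minimal subset of $Y$ and any ergodic measure on $Y$. If either were homogeneous, $Y$ would contain an orbit of finite volume of a closed subgroup $L\supset A^\circ$. The Lie algebra of $L$ is the sum of that of $A^\circ$ and some root spaces. Since $L$ is unimodular, these roots come in opposite pairs. If there are none, then $Y$ contains a compact $A^\circ$-orbit, contrary to (1). Otherwise $L$ contains a factor of $G^\circ$, whose orbits are dense by irreducibility, contrary to (3). The last assertion follows from (1)--(3).
\end{proof}

We add three remarks.
\begin{itemize}
\item By \cite{Li}, the measures on $Y$ have zero entropy. So the entropy assumption there is necessary.
\item Corollary \ref{C:main} concerns minimal sets and measures, not only orbit closures. It therefore also rules out versions of the conjectures that allow irregular orbits to be asymptotic to homogeneous sets.
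\item We do not settle Littlewood's conjecture. The construction uses the product structure of $G^\circ$ and does not apply to $\SL_3(\RR)/\SL_3(\ZZ)$.
\end{itemize}

The proof encodes orbits by labelings of the square grid with six labels. Mozes \cite{Mo} described diagonal actions on $p$-adic quotients by tilings, and a substitution tiling underlies the counterexample of Adiceam, Nesharim and Lunnon \cite{ANL} to the $t$-adic Littlewood conjecture; see also \cite{LS}. We use these ideas in characteristic zero. Our matching rule is a form of Hirota's discrete sine-Gordon equation \cite{Hi}, and Lemma \ref{L:square} is a form of its zero curvature representation. The two main points are that this equation has aperiodic solutions with finitely many values, and that its spectral parameter can be taken to be a unit of $K$.

The labelings are constructed in Section \ref{S:2}. Theorem \ref{T:main} is proved in Sections \ref{S:3}--\ref{S:4}.

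\section{Preliminaries on labelings of the square grid}\label{S:2}

A vertex $(i,j)\in\ZZ^2$ is called \emph{even} or \emph{odd} according to the parity of $i+j$. A \emph{labeling} is a map $x:\ZZ^2\to\ZZ/6\ZZ$. We view $x(i,j)$ as the label of the unit square with lower left corner $(i,j)$. For $k\in\ZZ/6\ZZ$, let
$$r(k)=\frac{\sin(k\pi/3)-1}{\cos(k\pi/3)}.$$
With $u=2+\sqrt3$, the values of $r$ are
$$\begin{array}{c|cccccc}
k&0&1&2&3&4&5\\ \hline
r(k)&-1&-u^{-1}&u^{-1}&1&u&-u
\end{array}$$
So $r$ is injective, and for all $m\in\ZZ/6\ZZ$,
\begin{equation}\label{E:r1}
r(3-m)=-r(m),
\end{equation}
\begin{equation}\label{E:r2}
r(2-m)\,r(4-m)=r(3-m)\,r(3m+3).
\end{equation}
Indeed, for $m=0,\ldots,5$ both sides of \eqref{E:r2} equal $1,-u^{-1},-u^{-1},1,-u,-u$, respectively. This is an instance of the triple angle formula for the tangent.

Let $k_{NE},k_{NW},k_{SW},k_{SE}$ denote the labels of the four squares around a vertex. We say that a labeling is \emph{admissible} if squares with a common side have different labels, and
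\begin{align}
k_{NE}+k_{SW}&=k_{NW}+k_{SE} &&\text{at every even vertex},\label{E:even}\\
r(k_{NE})\,r(k_{SW})&=r(k_{NW})\,r(k_{SE}) &&\text{at every odd vertex}.\label{E:odd}
\end{align}
These conditions are preserved by reflections in horizontal and vertical grid lines. Let $\cA$ be the set of admissible labelings, which is compact in the product topology. It contains the chessboard labeling $x_*$ with labels $0$ and $3$. The group $\Lambda=(2\ZZ)^2$ acts on $\cA$ by $(z\cdot x)(w)=x(z+w)$.

For $m\in\ZZ/6\ZZ$, define a $3\times3$ block $B_m(a,b)$ by
\begin{equation}\label{E:block}
\begin{array}{c|ccc}
b=2&3-m&4-m&m-1\\
b=1&2-m&3m+3&4-m\\
b=0&m+1&2-m&3-m\\ \hline
&a=0&a=1&a=2
\end{array}
\end{equation}
For a labeling $x$, define $\sigma x$ by
$$(\sigma x)(3i+a,3j+b)=B_{x(i,j)}(a',b'),\qquad a,b\in\{0,1,2\}.$$
Here $a'=a$ if $i$ is even and $a'=2-a$ if $i$ is odd, and $b'$ is obtained from $b$ and $j$ in the same way. Thus each square is replaced by a block, and neighboring blocks are placed in mirror positions. We have
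\begin{equation}\label{E:equiv}
\sigma(z\cdot x)=(3z)\cdot\sigma x,\qquad z\in\Lambda.
\end{equation}

\begin{proposition}\label{P:sub}
If $x$ is admissible, then so is $\sigma x$.
\end{proposition}

\begin{proof}
Adjacent entries of \eqref{E:block} have different parities. Two squares that face each other across the boundary of two blocks occupy the same position in $B_m$ and $B_{m'}$, where $m\ne m'$. Their labels differ, because each boundary entry of \eqref{E:block} is injective in $m$. It remains to check \eqref{E:even} and \eqref{E:odd}. Using reflections, it suffices to consider the vertices of the block $[0,3]^2$.

\emph{Interior vertices.} At the even vertices $(1,1)$ and $(2,2)$ we need
$$(m+1)+(3m+3)\equiv2(2-m),\qquad(3m+3)+(m-1)\equiv2(4-m)\pmod6,$$
and both hold. At the odd vertices $(2,1)$ and $(1,2)$ the condition is \eqref{E:r2}.

\emph{Vertices in the interior of a side.} Two of the four labels come from $B_m$, and the other two come from the same positions of some $B_{m'}$. At an even vertex, the two labels from $B_m$ are $\{2-m,3-m\}$ or $\{3-m,4-m\}$. Their difference does not depend on $m$, so \eqref{E:even} holds. At an odd vertex they are $\{m+1,2-m\}$ or $\{m-1,4-m\}$. By \eqref{E:r1}, the ratio of their $r$-values is $-1$ for every $m$, so \eqref{E:odd} holds.

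\emph{Corners.} The vertex $(3i,3j)$ has the same parity as $(i,j)$. If it is even, its four labels are obtained from those around $(i,j)$ by adding a common constant $\pm1$. If it is odd, they are obtained by $m\mapsto3-m$, which multiplies each $r$-value by $-1$. In both cases the condition is inherited from $x$.
\end{proof}

Let
$$X_n=\bigcup_{z\in\Lambda}z\cdot\sigma^n\cA,\qquad X=\bigcap_{n=0}^\infty X_n.$$
By \eqref{E:equiv}, the union may be taken over $z\in\Lambda/3^n\Lambda$. So the sets $X_n$ are compact and $\Lambda$-invariant. They decrease by Proposition \ref{P:sub}, and hence $X\ne\emptyset$.

The next lemma is the source of aperiodicity. For a nonzero integer $i=3^ei'$ with $3\nmid i'$, put $\chi(i)=1$ if $i'\equiv2\pmod3$, and $\chi(i)=-1$ otherwise.

\begin{lemma}\label{L:row}
Let $y\in\sigma^n\cA$, and let $i$ be an integer not divisible by $3^n$. Then
$$\frac{r(y(i-1,0))}{r(y(i,0))}=-1\ \text{ if $i$ is odd},\qquad y(i,0)-y(i-1,0)=\chi(i)\ \text{ if $i$ is even}.$$
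\end{lemma}

\begin{proof}
We use induction on $n$, the case $n=0$ being empty. Write $y=\sigma x$ with $x\in\sigma^{n-1}\cA$. With $m=x(2l,0)$ and $m'=x(2l+1,0)$, the labels $y(6l,0),\ldots,y(6l+5,0)$ are
$$m+1,\quad2-m,\quad3-m,\quad3-m',\quad2-m',\quad m'+1.$$
In view of \eqref{E:r1}, this proves the lemma when $3\nmid i$. It also shows that when $3\mid i$, the ratio or difference for $y$ at $i$ equals that for $x$ at $i/3$. Since $\chi(i)=\chi(i/3)$, the induction hypothesis applies.
\end{proof}

\section{The invariant set}\label{S:3}

Let $K$ be as in Theorem \ref{T:main}, with ring of integers $\mathcal O$ and real embeddings $\tau_1,\tau_2$. Let $t\in\mathcal O$ be a unit with
$$\tau_1(t)=T>1,\qquad\tau_2(t)=T^{-1}.$$
We may take $T$ as large as we wish. Put $N=1+t^2$ and
$$q=-v_1^2+Nv_2^2+3Nv_3^2,\qquad\Gamma=\SO(q,\mathcal O[\tfrac12]).$$
Let $\SO(2,1)\cong\mathrm{PGL}_2(\RR)$ be the special orthogonal group of $-v_1^2+v_2^2+v_3^2$, and let $G=\SO(2,1)\times\SO(2,1)$. Its identity component is $G^\circ$. For a $3\times3$ matrix $M$ over $K$, denote
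$$\iota_i(M)=D_i\,\tau_i(M)\,D_i^{-1},\qquad D_i=\mathrm{diag}\big(1,\sqrt{\tau_i(N)},\sqrt{3\tau_i(N)}\big).$$
We regard $\Gamma$ as a subgroup of $G$ by means of $(\iota_1,\iota_2)$.

\begin{lemma}\label{L:lattice}
$\Gamma$ is an irreducible cocompact lattice in $G$.
\end{lemma}

\begin{proof}
At each of the two places above $2$, the completion of $K$ is $\QQ_2$ and $t^2\equiv1\pmod8$. So $N$ has valuation $1$. The form $v_2^2+3v_3^2$ is the norm form of the unramified extension $\QQ_2(\sqrt{-3})$, so its values at nonzero vectors have even valuation. Hence $q$ is anisotropic at these places, and its orthogonal group there is compact. It follows that $\SO(q,\mathcal O)$ has finite index in $\Gamma$. Since $\SO(q)$ is absolutely simple and anisotropic over $K$, the group $\SO(q,\mathcal O)$ is an irreducible cocompact lattice in $G$ by the theorem of Borel and Harish-Chandra \cite{BH}.
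\end{proof}

Let $p^\pm=(1,\pm1,0)^{\mathsf T}$. Let $A\cong\RR^\times\times\RR^\times$ be the subgroup of $G$ that fixes the isotropic lines $\RR p^+$ and $\RR p^-$ in both factors. Its identity component is $A^\circ$, and it meets every component of $G$. A point of $G/A$ is the same as a quadruple $(\xi_1^+,\xi_1^-,\xi_2^+,\xi_2^-)$ of isotropic lines with $\xi_i^+\ne\xi_i^-$. We give $G/A$ the metric coming from the angular metric on $\mathbb P^2(\RR)$.

\begin{proposition}\label{P:main}
If $T$ is large enough, there exist compact sets $\Omega\subset G$ and $A_0\subset A$ and a map $g:\cA\to\Omega$ with the following properties.
\begin{itemize}
\item[(a)] If $x,x'\in\cA$ agree on $[-2n-1,2n+1]^2$, then the distance between $g(x)A$ and $g(x')A$ is $O(2^{-n})$.
\item[(b)] For $x\in\cA$ and $z\in\Lambda$, we have $g(z\cdot x)\in\Gamma g(x)A$.
\item[(c)] For $x\in\cA$ and $a\in A$, there exists $z\in\Lambda$ with $g(x)a\in\Gamma g(z\cdot x)A_0$.
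\item[(d)] For $x\in X$, the subset $\{g(z\cdot x)A:z\in\Lambda\}$ of $G/A$ is infinite.
\end{itemize}
\end{proposition}

We postpone the proof to Section \ref{S:4} and first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{T:main} from Proposition \ref{P:main}]
For a closed $\Lambda$-invariant set $X'\subset\cA$, let
$$Z(X')=\{g(x)A:x\in X'\}\subset G/A,\qquad Y(X')=\{\Gamma g(x)a:x\in X',\ a\in A\}\subset\Gamma\bs G.$$
By (a), the map $x\mapsto g(x)A$ is continuous. So $Z(X')$ is compact, and so is $\Omega(X')=\{h\in\Omega:hA\in Z(X')\}$. By (c),
\begin{equation}\label{E:Y}
Y(X')\text{ is the image of }\Omega(X')\times A_0\text{ under }(h,a)\mapsto\Gamma ha.
\end{equation}
Thus $Y(X')$ is compact and $A$-invariant. We verify (1)--(3) for $Y(X)$ and $A$.

Suppose that $\Gamma g(x)A$ is a compact orbit for some $x\in X$. Then the $\Gamma$-orbit of $g(x)A$ in $G/A$ is closed and countable. By Baire's theorem it has an isolated point, and hence it is discrete. So it meets the compact set $Z(X)$ in a finite set. By (b), this finite set contains $g(z\cdot x)A$ for all $z\in\Lambda$. This contradicts (d) and proves (1).

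Continuous maps commute with decreasing intersections of compact sets. So \eqref{E:Y} gives $Y(X)=\bigcap_nY(X_n)$, and any neighborhood of $Y(X)$ contains some $Y(X_n)$. By \eqref{E:equiv}, the $\Lambda$-orbit $X'$ of $\sigma^nx_*$ is a finite subset of $X_n$. By (b), the compact set $Y(X')\subset Y(X_n)$ is a single $A$-orbit. This proves (2).

A square box with at most $3^n$ squares on each side meets at most four blocks of $\sigma^n$. The restriction of $x\in X_n$ to such a box is therefore determined by a class in $\Lambda/3^n\Lambda$ and four labels. So there are at most $6^4\cdot9^n$ such restrictions. By (a), $Z(X)$ can be covered by $O(R^2)$ balls of radius $O(2^{-R})$ for every $R\ge1$. Thus $Z(X)$ has box dimension zero, and its preimage in $G$ has Hausdorff dimension $2$. This proves (3).

Finally, let $\Gamma^\circ=\Gamma\cap G^\circ$. Then $\Gamma^\circ\bs G^\circ$ is a component of $\Gamma\bs G$, and every $A$-orbit meets it. Since $A^\circ$ has finite index in $A$, the intersection $Y$ of $Y(X)$ with this component has the required properties.
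\end{proof}

\section{Proof of Proposition \ref{P:main}}\label{S:4}

We first turn labelings into elements of $\Gamma$. For $k\in\ZZ/6\ZZ$ and $\rho\in\pm u^\ZZ$, let
$$P(k)=\begin{pmatrix}1&0&0\\0&c&-\sqrt3\,s\\0&s/\sqrt3&c\end{pmatrix},\qquad
Q(\rho)=\begin{pmatrix}1&0&0\\0&C&\sqrt3\,S\\0&S/\sqrt3&C\end{pmatrix},$$
where
$$c=\cos\frac{k\pi}3,\quad s=\sin\frac{k\pi}3,\quad C=\frac{\rho+\rho^{-1}}2,\quad S=\frac{\rho-\rho^{-1}}2.$$
Then $P$ and $Q$ are homomorphisms into $\SL_3(\ZZ[\frac12])$. The matrices $P(k)$ preserve $q$, and the matrices $Q(\rho)$ preserve
$$q^*=v_1^2-Nv_2^2+3Nv_3^2.$$
Let
$$H=\begin{pmatrix}t&N&0\\1&t&0\\0&0&1\end{pmatrix},\qquad
V=\begin{pmatrix}1/t&N/t&0\\1/t&1/t&0\\0&0&1\end{pmatrix}.$$
These matrices have entries in $\mathcal O$ and determinant $-1$, and $q(Hv)=q(Vv)=q^*(v)$.

\begin{lemma}\label{L:square}
For every $k\in\ZZ/6\ZZ$, we have $\big(HQ(r(k))V^{-1}P(k)\big)^2=1$.
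\end{lemma}

\begin{proof}
For $\rho=r(k)$ we have $C=-1/c$ and $S=s/c$. The upper left block of $V^{-1}$ is $t^{-1}\left(\begin{smallmatrix}-1&N\\1&-1\end{smallmatrix}\right)$. So $W=HQ(\rho)V^{-1}$ has entries
$$W_{11}=\frac{NC}t-1,\quad W_{22}=\frac Nt-C,\quad W_{33}=C,\quad W_{23}=\sqrt3\,tS,\quad W_{32}=-\frac S{\sqrt3\,t}.$$
It follows that
$$\mathrm{tr}\,(WP(k))=-1+\frac Nt\,(C+c+Ss)=-1.$$
The matrix $WP(k)$ lies in $\SO(q)$. Over $\mathbb C$, this group is the adjoint image of $\SL_2$, and $\mathrm{tr}\,\mathrm{Ad}(h)=(\mathrm{tr}\,h)^2-1$. So an element of trace $-1$ is an involution.
\end{proof}

A \emph{flag} is a pair $(z,e)$, where $z\in\ZZ^2$ and $e\in\{\pm e_1,\pm e_2\}$, with $e_1=(1,0)$ and $e_2=(0,1)$. We call it horizontal or vertical according to the direction $e$.

\begin{lemma}\label{L:frame}
For $x\in\cA$ there is a unique map $F_x$ from flags to $\mathrm{GL}_3(\mathcal O[\frac12])$ such that $F_x(0,e_1)=1$ and the following hold.
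\begin{itemize}
\item If $z$ is even, then $F_x(z+e,-e)$ equals $F_x(z,e)H$ for horizontal $e$, and $F_x(z,e)V$ for vertical $e$.
\item Let $e$ be horizontal, $e'$ be vertical, and $k$ be the label of the square spanned by $e$ and $e'$ at $z$. Then $F_x(z,e)=F_x(z,e')P(k)$ if $z$ is even, and $F_x(z,e')=F_x(z,e)Q(r(k))$ if $z$ is odd.
\end{itemize}
\end{lemma}

\begin{proof}
Place the flag $(z,e)$ at the point $z+\frac13e$, and join two flags if they are related by one of the rules. We obtain the tiling of the plane with a small square around each vertex and an octagon inside each unit square. Since the plane is simply connected, it suffices to show that the rules are consistent around each face. For the small squares, this is \eqref{E:even} and \eqref{E:odd}. For the octagons, it is Lemma \ref{L:square}.
\end{proof}

For $z\in\Lambda$, let $\gamma(x,z)=F_x(z,e_1)$. A path of flags from $(0,e_1)$ to $(z,e_1)$ changes the parity of the vertex an even number of times. So $\gamma(x,z)$ preserves $q$ and has determinant $1$, that is, $\gamma(x,z)\in\Gamma$. By uniqueness, $F_x(z+w,e)=\gamma(x,z)F_{z\cdot x}(w,e)$. In particular,
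\begin{equation}\label{E:cocycle}
\gamma(x,z+z')=\gamma(x,z)\,\gamma(z\cdot x,z'),\qquad z,z'\in\Lambda.
\end{equation}
For fixed $z$, the function $\gamma(\cdot,z)$ takes finitely many values.

Since adjacent labels are different and $r$ is injective, the values of $F_x$ at opposite flags of a vertex differ by a right factor $P(d)$ with $d\ne0$ if the vertex is even, and $Q(\rho)$ with $\rho\ne1$ if it is odd. Write $F_x(0,e)=P(k_e(x))$. Then $k_e(x)\ne k_{-e}(x)$, and
\begin{equation}\label{E:ray}
F_x(2ne,e)=P(k_e(x))\,M_1\cdots M_n,\qquad M_j=EQ(\rho_j)E^{-1}P(d_j).
\end{equation}
Here $E=H$ for horizontal $e$ and $E=V$ for vertical $e$. Also $d_j\ne0$, and $\rho_j$ is a ratio of two different values of $r$. For $e=e_1$ we have $k_e(x)=0$ and
\begin{equation}\label{E:letters}
\rho_j=\frac{r(x(2j-2,0))}{r(x(2j-1,0))},\qquad d_j=x(2j,0)-x(2j-1,0).
\end{equation}

\begin{proof}[Proof of Proposition \ref{P:main}]
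Throughout the proof, implied constants are independent of $T$.

\textbf{Step 1.} We describe the matrices $M_j$ at the two real places. The matrices $\bar P(k)=\iota_i(P(k))$ and $\bar Q(\rho)=\iota_i(Q(\rho))$ do not depend on $i$ or $T$. They are obtained from $P(k)$ and $Q(\rho)$ by deleting the factors $\sqrt3$. With
$$J(w)=\begin{pmatrix}w&\sqrt{1+w^2}&0\\ \sqrt{1+w^2}&w&0\\0&0&1\end{pmatrix},$$
we have $J(w)^{-1}=J(-w)$ and
$$\iota_1(H)=\iota_2(V)=J(T),\qquad\iota_2(H)=\iota_1(V)=J(T^{-1}).$$
Let $e=\pm e_i$. Then $\iota_{3-i}(M_j)$ lies in a compact subset of $\SO(2,1)$ independent of $T$, while $\iota_i(M_j)$ is one of the finitely many matrices
$$M=J(T)\bar Q(\rho)J(T)^{-1}\bar P(d),\qquad\rho\ne1,\ d\ne0.$$
As $T\to\infty$, the matrix $T^{-2}M$ converges to the rank one matrix $p^+\ell$, where $\ell=(C-1)(1,-1,0)\bar P(d)$. Note that
$$\ell p^+=(C-1)\Big(1-\cos\frac{d\pi}3\Big)\ne0.$$
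Fix a closed ball $\cB\subset\mathbb P^2(\RR)$ centered at $\RR p^+$, so small that none of the forms $\ell$ vanishes on $\cB$ and the six balls $\bar P(k)\cB$ are disjoint. On $\cB$, the projective map defined by $M$ converges in the $C^1$ topology to the constant $\RR p^+$. So for large $T$,
\begin{equation}\label{E:cone}
M\cB\subset\cB,\quad M|_\cB\text{ is }\tfrac12\text{-Lipschitz},\quad |Mv|\asymp T^2|v|\ \text{ whenever }\RR v\in\cB.
\end{equation}

\textbf{Step 2.} We define $g$ and prove (a). Let $e=\pm e_i$. By \eqref{E:ray} and \eqref{E:cone}, the sets $\iota_i(F_x(2ne,e))\cB$ are nested and have diameter $O(2^{-n})$. Let
$$\xi_i^\pm(x)\in\bar P(k_e(x))\cB$$
be their common point. It is isotropic because $p^+$ is. Since $k_e(x)\ne k_{-e}(x)$, the lines $\xi_i^+(x)$ and $\xi_i^-(x)$ lie in two different balls $\bar P(k)\cB$. So the quadruple of these lines lies in a compact subset of $G/A$ independent of $x$ and $T$. Choose a compact set $\Omega\subset G$, independent of $T$, that maps onto this subset. Then choose $g(x)\in\Omega$ such that
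$$g(x)A=\big(\xi_1^+(x),\xi_1^-(x),\xi_2^+(x),\xi_2^-(x)\big).$$
Since $F_x(2ne,e)$ depends only on the labels in $[-2n-1,2n+1]^2$, we obtain (a).

\textbf{Step 3.} We prove (b). Let $e=\pm e_i$ and $h_n=\iota_i(F_x(2ne,e))$. By \eqref{E:cone}, $\|h_n\|\to\infty$. The singular values of $h_n\in\SO(2,1)$ are $\|h_n\|$, $1$ and $\|h_n\|^{-1}$, so every limit point of $h_n/\|h_n\|$ has rank one. Its kernel does not contain $\cB$, and hence its image is $\xi_i^\pm(x)$. This remains true if $h_n$ is multiplied on the right by elements of a finite subset of $\SO(2,1)$. In particular, it holds for the sequence $\iota_i(\gamma(x,2ne))$. By \eqref{E:cocycle},
$$\gamma(x,z)\,\gamma(z\cdot x,2ne)=\gamma(x,2ne)\,\gamma((2ne)\cdot x,z),$$
and the last factor takes finitely many values. Letting $n\to\infty$, we obtain $\iota_i(\gamma(x,z))\,\xi_i^\pm(z\cdot x)=\xi_i^\pm(x)$. Therefore
\begin{equation}\label{E:a}
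a(x,z):=g(x)^{-1}\gamma(x,z)\,g(z\cdot x)\in A.
\end{equation}
This proves (b).

\textbf{Step 4.} We prove (c). Let $\lambda:A\to\RR^2$ be the homomorphism whose $i$th coordinate is the logarithm of the modulus of the eigenvalue at $p^+$ in the $i$th factor. It is a proper map. By \eqref{E:ray},
$$\gamma(x,2e_i)=P(k_{e_i}(x))\,M_1\,P(k_{e_i}(x'))^{-1},\qquad x'=(2e_i)\cdot x.$$
Since $\xi_i^+(x')\in\bar P(k_{e_i}(x'))\cB$, it follows from \eqref{E:cone} that $\iota_i(\gamma(x,2e_i))$ expands this line by a factor $\asymp T^2$. On the other hand, $\iota_{3-i}(\gamma(x,2e_i))$ is bounded by Step 1. As $g$ takes values in $\Omega$, we get
$$\lambda(a(x,2e_i))=(2\log T)\,e_i+O(1),\qquad x\in\cA.$$
Fix $x$ and put $\phi(z)=\lambda(a(x,z))$. By \eqref{E:cocycle} and \eqref{E:a}, $a(x,z+z')=a(x,z)a(z\cdot x,z')$. Hence
$$\phi(z\pm2e_i)-\phi(z)=\pm(2\log T)\,e_i+O(1),\qquad z\in\Lambda.$$
Let $T$ be large, and let $a\in A$. If some coordinate of $\lambda(a)-\phi(z)$ exceeds $2\log T$ in absolute value, then one of the four moves $z\mapsto z\pm2e_i$ lowers the $\ell^1$-norm of $\lambda(a)-\phi(z)$ by at least $\log T$. After finitely many moves we reach $z\in\Lambda$ with
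$$a(x,z)^{-1}a\in A_0:=\lambda^{-1}\big([-2\log T,2\log T]^2\big).$$
Then $g(x)a=\gamma(x,z)g(z\cdot x)\,a(x,z)^{-1}a\in\Gamma g(z\cdot x)A_0$.

\textbf{Step 5.} We prove (d). Let $x\in X$ and $n\ge1$. The $\Lambda$-orbit of $x$ contains some $y\in\sigma^{n+2}\cA$. It also contains $y'=(2\cdot3^n,0)\cdot y$. Consider the factors $M_j$ of \eqref{E:ray} for $e=e_1$ and $1\le j\le3^n$. Since $4\cdot3^n<3^{n+2}$, Lemma \ref{L:row} and \eqref{E:letters} show that $\rho_j=-1$ for both $y$ and $y'$, and that
$$d_j=\chi(2j)\ \text{ for }y,\qquad d_j=\chi(2j+2\cdot3^n)\ \text{ for }y'.$$
These two numbers are equal for $j<3^n$. For $j=3^n$ they are $1$ and $-1$. So there is an invertible matrix $h$ such that
$$\xi_1^+(y)\in h\bar P(1)\cB,\qquad\xi_1^+(y')\in h\bar P(-1)\cB.$$
Thus $\xi_1^+(y)\ne\xi_1^+(y')$. Since the first $3^n-1$ factors agree, \eqref{E:cone} shows that the distance between these two lines is $O(2^{-3^n})$. As $n$ is arbitrary, the set $\{\xi_1^+(z\cdot x):z\in\Lambda\}$ contains distinct points that are arbitrarily close. So it is infinite. This proves (d) and completes the proof.
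\end{proof}

\end{document}
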